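\documentclass[11pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=27mm]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\Isom}{Is}
\DeclareMathOperator{\Rips}{Rips}

\begin{document}
\title[Irreducible lattices are finitely generated]{Irreducible lattices in products\\ are finitely generated and undistorted}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every irreducible lattice in a product of compactly generated locally compact groups is finitely generated, undistorted, exponentially integrable and weakly cocompact. The normal subgroup theorem and the superrigidity theorems for such products therefore apply to all non-uniform irreducible lattices. We also obtain higher finiteness properties, notably for CAT(0) lattices.
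\end{abstract}
\maketitle

\section{The Finite Generation Theorem for lattices in products}

\begin{flushright}
\small\itshape I should advise you to walk the other way.\\
\upshape L. Carroll, \emph{Through the Looking-Glass}, 1871
\end{flushright}

\medskip
Let $G=G_1\times\dots\times G_n$ be a product of compactly generated locally compact groups and let $\Gamma<G$ be a lattice. Call $\Gamma$ \textbf{irreducible} if its projection to each factor is dense. (All locally compact groups in this paper are second countable.)

Cocompact irreducible lattices share much of the rigidity of higher rank arithmetic groups, by work of Shalom~\cite{Sh}, Bader--Shalom~\cite{BS} and Monod~\cite{Mo}. For non-uniform lattices, these theorems come with additional hypotheses: finite generation, square-integrability and, in some cases, weak cocompactness. Finite generation is also assumed in much of the theory of CAT(0) lattices due to Caprace--Monod~\cite{CM}, including all items but the first of their Euclidean Factor Theorem~\cite[Theorem~2]{CMerr}.

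These hypotheses have been verified for two main families. For lattices in semi-simple groups over local fields, the proof of finite generation was completed by Raghunathan~\cite{Ra89}. Undistortion is the theorem of Lubotzky--Mozes--Raghunathan~\cite{LMR}, from which Shalom deduced square-integrability~\cite[\S2]{Sh}; for weak cocompactness see~\cite{BL}. For Kac--Moody lattices, integrability is due to R\'emy~\cite{Re} and undistortion to Caprace--R\'emy~\cite{CR}. These proofs use the structure of algebraic groups or of twin buildings. To our knowledge, even finite generation was open in general.

We prove that all these properties are automatic. For $I\se\{1,\dots,n\}$, set $G_I=\prod_{i\in I}G_i$. A subgroup of $G$ is \textbf{cocompact over $G_I$} if the closure of its projection to $G_I$ is cocompact in $G_I$. In particular, an irreducible lattice is cocompact over each factor.

\begin{thm}\label{thm:main}
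Let $G=G_1\times\dots\times G_n$ be a product of compactly generated locally compact groups and let $\Gamma<G$ be a lattice which is cocompact over each factor.
\begin{enumerate}[(i),leftmargin=2em]
\item\label{it:fg} $\Gamma$ is finitely generated, and the inclusion $\Gamma\to G$ is a quasi-isometric embedding for the word metrics.
\item\label{it:int} The volume of the complement of the ball of radius $t$ in $\Gamma\backslash G$ decays exponentially with $t$. Moreover, there are a Borel section $s\colon\Gamma\backslash G\to G$ and $\alpha>0$ such that
$$\int_{\Gamma\backslash G}\exp\big(\alpha\,|s(\omega)\,g\,s(\omega g)^{-1}|_\Gamma\big)\,d\omega<\infty\qquad\text{for all }g\in G,$$
where $|\cdot|_\Gamma$ is a word length. In particular, $\Gamma$ is $p$-integrable for all $p<\infty$.
\item\label{it:gap} $\Gamma$ is weakly cocompact: the representation of $G$ on the space $L^2_0(\Gamma\backslash G)$ of functions of mean zero has no almost invariant vectors.
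\end{enumerate}
\end{thm}

We deduce an exact criterion for finite generation, and unconditional forms of two theorems from~\cite{Sh} and~\cite{BS}. Regarding the second item, compare the questions in~\cite[\S7]{CM}.

\begin{cor}\label{cor:rigid}
Let $\Gamma$ be a lattice in a product $G=G_1\times\dots\times G_n$ of locally compact groups.
\begin{enumerate}[(i),leftmargin=2em]
\item\label{it:crit} $\Gamma$ is finitely generated if and only if the closure of its projection to each factor is compactly generated.
\end{enumerate}
Suppose in addition that $G$ is compactly generated and that $\Gamma$ is irreducible.
\begin{enumerate}[resume*]
\item\label{it:char} Every homomorphism $\Gamma\to\RR$ extends continuously to $G$.
\item\label{it:nst} If $n=2$ and both factors are non-discrete and topologically simple, then every non-trivial normal subgroup of $\Gamma$ has finite index.
\end{enumerate}
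\end{cor}

Finite generation is the case $k=1$ of the next result. Coarse connectivity is recalled in Section~\ref{sec:higher}; a group is coarsely $1$-connected exactly when it is compactly presented~\cite[Ch.~8]{CH}.

\begin{thm}\label{thm:higher}
Let $G=G_1\times\dots\times G_n$ be as in Theorem~\ref{thm:main} and let $1\leq k\leq n$. Let $\Gamma<G$ be a lattice which is cocompact over every product of $k$ factors. If $G$ is coarsely $(k-1)$-connected, then $\Gamma$ is of type $\mathrm F_k$.
\end{thm}

\begin{cor}\label{cor:cat}
Let $X=X_1\times\dots\times X_n$ be a product of proper {\upshape CAT(0)} spaces and let $\Gamma<\prod_i\Isom(X_i)$ be a lattice. Suppose that $\Gamma$ acts cocompactly on every product of $k$ factors, where $1\leq k\leq n$. Then $\Gamma$ is of type $\mathrm F_k$ and its orbit maps $\Gamma\to X$ are quasi-isometric embeddings.
\end{cor}

The proofs rest on one observation. A random walk in one factor moves a path in another factor without stretching it, and brings each of its points back to the thick part of $\Gamma\backslash G$. Comparing the return times of nearby points gives both a spectral gap and a way of shortening paths.

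For semi-simple groups, recurrence estimates like Lemma~\ref{lem:tail} below are due to Eskin--Margulis~\cite{EM}. Random flats were used by Leuzinger--Young~\cite{LY} to construct fillings in arithmetic groups, and the product structure was exploited for a similar purpose by Bestvina--Eskin--Wortman~\cite{BEW}. The hypothesis of Theorem~\ref{thm:higher} is analogous to the virtual surjection condition of Bridson--Howie--Miller--Short for subdirect products~\cite{BHMS}.

\medskip
In order to argue by induction on $n$, we allow non-discrete subgroups. Let thus $G=G_1\times\dots\times G_n$ be compactly generated and unimodular, and let $H<G$ be a closed subgroup such that $\Omega=H\backslash G$ carries a $G$-invariant probability measure $\pi$. Then $H$ is unimodular. This covers the case of lattices, since a group containing a lattice is unimodular.

Fix an open, symmetric, relatively compact identity neighbourhood $B_i$ generating $G_i$. For $J\se\{1,\dots,n\}$, let $\mu_J$ be the normalised restriction of the Haar measure of $G_J$ to $B_J=\prod_{i\in J}B_i$. It is a symmetric probability measure. For a real function $f$ on $\Omega$, put $(xf)(\omega)=f(\omega x)$ and
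$$P_Jf=\int xf\,d\mu_J(x),\qquad D_J(f)=\sup_{x\in B_J}\|xf-f\|,$$
where $\|\cdot\|$ is the norm of $L^2(\Omega,\pi)$. We omit $J$ from the notation when $J=\{1,\dots,n\}$. The \textbf{$J$-walk} $(X_t)_{t\geq0}$ starts at the identity and is multiplied on the right by independent increments of law $\mu_J$.

The word length with respect to $B$ is $|g|=\max_i|g_i|$, and we endow $G$ with the distance $|g^{-1}g'|$. Let $o\in\Omega$ be the trivial coset. The \textbf{depth} of $\omega\in\Omega$ is
$$\delta(\omega)=\min\{|g| : \omega=og\},$$
and we set $\Omega_R=\{\delta\leq R\}$. For $g\in G$ we write $\delta(g)=\delta(og)$; this is the distance from $g$ to $H$. Finally, call $J$ \textbf{large} if $\Omega=\Omega_RG_J$ for some $R$. Equivalently, $H$ is cocompact over the product of the factors outside $J$. The letter $C$ denotes constants $\geq 1$ that may change from line to line.

\begin{lem}\label{lem:kernel}
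We have $Pf(\omega)=\int\kappa(\omega,\eta)f(\eta)\,d\pi(\eta)$ for a kernel satisfying $0\leq\kappa(\omega,\eta)\leq C^{\delta(\omega)+1}$.
\end{lem}

\begin{proof}
By Weil's formula, we can take $\kappa(oa,og)=\lambda(H\cap aBg^{-1})$ for a suitable Haar measure $\lambda$ on $H$. Set $v(a)=\lambda(H\cap aB^2a^{-1})$. If $h\in H\cap aBc$, where $c\in G$, then $H\cap aBc\se(H\cap aB^2a^{-1})h$. Hence $\lambda(H\cap aBc)\leq v(a)$ for all $c$, and in particular $\kappa(oa,\cdot)\leq v(a)$.

Cover $B^4$ by $N$ right translates of $B$. For $b\in B$, we obtain
$$v(ab)\leq\lambda(H\cap aB^4a^{-1})\leq Nv(a).$$
Therefore $v(a)\leq N^{|a|}v(e)$.
\end{proof}

We write $\nu_{J,M}=\frac1M\sum_{m=1}^M\mu_J^{*m}$.

\begin{lem}\label{lem:return}
Fix $J$ and $R$. If $R_0$ is large enough, then for every $R'$ there is $M$ such that
$$\nu_{J,M}\{x : \omega x\in\Omega_{R_0}\}\geq3/4\qquad\text{for all }\omega\in\Omega_RG_J\cap\Omega_{R'}.$$
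\end{lem}

\begin{proof}
Let $u$ be the indicator function of $\{\delta\geq R_0\}$ and let $\bar u$ be its orthogonal projection to the space of $G_J$-invariant vectors. Then $0\leq\bar u\leq1$ and $\int\bar u=\pi\{\delta\geq R_0\}$. By Lemma~\ref{lem:kernel}, we have $P\bar u\leq1/8$ on $\Omega_R$ if $R_0$ is large enough. The function $P\bar u$ is continuous, and it is $G_J$-invariant because $G_J$ is normal. Thus $P\bar u\leq1/8$ on $\Omega_RG_J$.

The vectors fixed by $P_J$ are the $G_J$-invariant ones. By the mean ergodic theorem, $u_M=\frac1M\sum_{m=0}^{M-1}P_J^mu$ converges to $\bar u$ in $L^2$. Let $g\in B$ have component $g_J$ in $G_J$, and let $y\in G_J$. The other components of $g$ commute with $y$, so that $\delta(\omega g_Jy)>R_0$ implies $\delta(\omega gy)\geq R_0$. It follows that
$$\nu_{J,M}\{x:\omega x\notin\Omega_{R_0}\}\leq Pu_M(\omega)\leq P\bar u(\omega)+C^{R'+1}\|u_M-\bar u\|$$
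for $\omega\in\Omega_{R'}$. It remains to take $M$ large.
\end{proof}

The product structure enters in an essential way in the following inequality.

\begin{prop}\label{prop:gap}
Suppose that $H$ is cocompact over each factor and that $J$ is large. Then there are $R_0$ and $C$ such that
$$\|f\|\leq C\big(\|\one_{\Omega_{R_0}}f\|+D_J(f)\big)\qquad\text{for all }f\in L^2(\Omega).$$
\end{prop}

\begin{proof}
We use induction on $n$. If $n=1$, then $\Omega$ is compact and there is nothing to prove. Let $n\geq2$. The complement of any single index is large, and $D_J$ increases with $J$. We may therefore assume that there is an index $j\notin J$.

Let $H'$ be the closure of the image of $H$ in $G'=G/G_j$. We endow $\Omega'=H'\backslash G'$ with the image of $\pi$. The induction hypothesis applies to $H'<G'$ and $J$, with some radius $R\geq1$. The preimage of $\Omega'_R$ in $\Omega$ is $W=\Omega_RG_j$, since $B^R$ is open. Given $f\in L^2(\Omega)$, let $f'$ be the function on $\Omega'$ recording the $L^2$-norm of $f$ on each fibre. We have $\|f'\|=\|f\|$ and $D_J(f')\leq D_J(f)$. Hence
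\begin{equation}\label{eq:base}
\|f\|\leq C\big(\|\one_Wf\|+D_J(f)\big).
\end{equation}

We apply Lemma~\ref{lem:return} both to $\{j\}$ and to the large set $J$. This provides $K=\Omega_{R_0}$ and $\nu=\nu_{J,M}$ with the following properties, where $(Y_t)$ denotes the $\{j\}$-walk.
\begin{enumerate}[(a),leftmargin=2em]
\item For each $\omega\in W$, the trajectory $\omega Y_t$ meets $K$ with probability at least $3/4$.
\item For each $\omega\in\Omega_{R_0+1}$, we have $\nu\{x:\omega x\in K\}\geq3/4$.
\end{enumerate}
Using the \emph{same} walk $(Y_t)$ for all starting points, define
$$\tau(\omega)=\inf\{t\geq0:\omega Y_t\in K\}\in\{0,1,\dots,\infty\}$$
and
$$\sigma(\omega,\eta)=\PP\big(\tau(\eta)<\tau(\omega)\big)-\PP\big(\tau(\omega)<\tau(\eta)\big).$$
The function $\sigma$ is antisymmetric and $|\sigma|\leq1$.

Let $\omega\notin K$ and fix a trajectory for which $t=\tau(\omega)$ is finite. Then $t\geq1$ and $\omega Y_{t-1}\in\Omega_{R_0+1}$. Since $G_J$ commutes with $G_j$, property~(b) shows that
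$$\omega x\,Y_{t-1}=\omega Y_{t-1}\,x\in K$$
for a set of $x$ of $\nu$-measure at least $3/4$. For these $x$ we have $\tau(\omega x)<\tau(\omega)$. For a trajectory with $\tau(\omega)=\infty$, the inequality $\tau(\omega)<\tau(\omega x)$ never holds. Combining this with~(a), we find
$$\int\sigma(\omega,\omega x)\,d\nu(x)\geq\tfrac12\,\PP\big(\tau(\omega)<\infty\big)\geq\tfrac38\one_W(\omega)\qquad(\omega\notin K).$$

We conclude as in the proof of Cheeger's inequality. The involution $(\omega,x)\mapsto(\omega x,x^{-1})$ preserves $\pi\otimes\nu$. Therefore, if $f$ vanishes on $K$, then
\begin{align*}
\tfrac38\|\one_Wf\|^2&\leq\iint f(\omega)^2\sigma(\omega,\omega x)\,d\nu\,d\pi
=\frac12\iint\big(f(\omega)^2-f(\omega x)^2\big)\sigma(\omega,\omega x)\,d\nu\,d\pi\\
&\leq\frac12\int\|f+xf\|\,\|f-xf\|\,d\nu(x)\leq M\,\|f\|\,D_J(f).
\end{align*}
Together with~\eqref{eq:base}, this yields $\|f\|\leq CD_J(f)$. For an arbitrary $f$, apply this inequality to $f-\one_Kf$ and note that $D_J(\one_Kf)\leq2\|\one_Kf\|$.
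\end{proof}

\begin{lem}\label{lem:tail}
Suppose that $H$ is cocompact over each factor. There are $R_1$, $C$ and $0<\rho<1$ such that $\pi\{\delta>t\}\leq C\rho^t$ and
\begin{equation}\label{eq:tail}
\PP\big(\delta(\omega X_s)>R_1\text{ for all }1\leq s\leq t\big)\leq C^{\delta(\omega)+1}\rho^t
\end{equation}
for all $t\geq0$, all $\omega\in\Omega$ and all large $J$, where $(X_s)$ is the $J$-walk.
\end{lem}

\begin{proof}
It is enough to treat one large set $J$ at a time. For $x,g\in B_J$ we have $\|xf-f\|\leq\|gf-f\|+\|xgf-f\|$. The density of $\mu_J^{*3}$ is continuous and positive on the closure of $B_J^2$. Thus, if $g$ has law $\mu_J$, the law of $xg$ is at most $C\mu_J^{*3}$. Averaging over $g$ gives
$$D_J(f)^2\leq C\int\|gf-f\|^2\,d\mu_J(g)=2C\,\langle f-P_Jf,f\rangle.$$
Let $K=\Omega_{R_0}$ be as in Proposition~\ref{prop:gap} and set $S=\one_{\Omega\setminus K}P_J\one_{\Omega\setminus K}$. We obtain $\langle Sf,f\rangle\leq\rho\|f\|^2$ for some $0<\rho<1$ and all $f$. As $S$ is self-adjoint and preserves positivity, $\|S\|\leq\rho$.

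The function $w_t=S^t\one_{\Omega\setminus K}$ is the probability of avoiding $K$ at times $0,\dots,t$, and $\int w_t\leq\rho^t$. It equals $1$ on $\{\delta>R_0+t\}$, which proves the first estimate. Put $R_1=R_0+1$. Replacing the first step by a step of law $\mu$, as in the proof of Lemma~\ref{lem:return}, shows that the probability in~\eqref{eq:tail} is at most $Pw_{t-1}(\omega)$ for $t\geq1$. Now apply Lemma~\ref{lem:kernel}.
\end{proof}

\begin{prop}\label{prop:undist}
If $H$ is cocompact over each factor, then $H$ is compactly generated and quasi-isometrically embedded in $G$.
\end{prop}

\begin{proof}
For $n=1$, this is the \v Svarc--Milnor lemma. The main case is $n=2$, where both $\{1\}$ and $\{2\}$ are large. Let
$$\Theta=\{g\in G:\delta(g)\leq R_1+1\}.$$
A \emph{segment} is a pair $(g,gx)$ of points of $\Theta$ with $x\in G_1\cup G_2$; its \emph{length} is $|x|$. A \emph{chain} is a finite sequence in which any two consecutive points form a segment.

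\medskip
We first construct a random chain. Let $g\in\Theta$ and $x\in G_i$ with $|x|\leq m$, where $m\geq1$. Choose $g=g_0,g_1,\dots,g_m=gx$ with $g_{a-1}^{-1}g_a\in B_i$. Let $(Y_t)$ be the walk in the other factor and set
$$\tau_a=\min\{t\geq0:\delta(g_aY_t)\leq R_1\},\qquad\sigma_0=0,\qquad\sigma_a=\min(\tau_{a-1},\tau_a)\quad(a\geq1).$$
These stopping times are almost surely finite by~\eqref{eq:tail}. Since the factors commute, the points $g_{a-1}Y_{\sigma_a}$ and $g_aY_{\sigma_a}$ differ on the right by an element of $B_i$. One of them has depth at most $R_1$, so both lie in $\Theta$. Therefore
\begin{equation}\label{eq:chain}
g=g_0Y_{\sigma_0},\ \ g_0Y_{\tau_0},\ \ g_0Y_{\sigma_1},\ \ g_1Y_{\sigma_1},\ \ g_1Y_{\tau_1},\ \ g_1Y_{\sigma_2},\ \dots,\ \ g_mY_{\sigma_m},\ \ g_mY_{\tau_m}
\end{equation}
is a chain. It consists of $m$ segments of length at most $1$ in the direction of $G_i$, and of $2m+1$ segments in the other direction, which we call \emph{transverse}. If $gx\in\Theta$, we can add one more transverse segment so as to end at $gx$.

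The length $L$ of a transverse segment is at most $\tau_a-\sigma$, for some $a$ and some stopping time $\sigma\leq\tau_a$ with $g_aY_\sigma\in\Theta$. By the strong Markov property and~\eqref{eq:tail}, we have $\PP(L>t)\leq C^{R_1+2}\rho^t$. Hence there is $r\geq1$, independent of $g$, $x$ and $m$, such that
\begin{equation}\label{eq:small}
\mathbf E\big(L\,\one_{L>r}\big)\leq1/8,\qquad\text{and thus}\quad\mathbf E(L)\leq r+1.
\end{equation}

\medskip
We claim that the endpoints of any segment of length $m$ are joined by a chain of at most $10m$ segments of length at most $r$. This is clear for $m=0$; let $m\geq1$ and argue by induction. The construction above joins the endpoints by $3m+2\leq5m$ segments. By~\eqref{eq:small}, those of length greater than $r$ have expected total length at most $(2m+2)/8\leq m/2$. Choose a trajectory for which this total is at most $m/2$, and apply the induction hypothesis to each of these long segments. The resulting chain has at most $5m+10\cdot m/2$ segments, as claimed.

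Let now $h=xy\in H$, with $x\in G_1$, $y\in G_2$ and $|h|=m\geq1$. Apply~\eqref{eq:chain} to $g=e$ and $x$. By~\eqref{eq:small}, some trajectory gives a chain of total length at most $cm$, where $c=3r+4$, from $e$ to a point $xz\in\Theta$ with $z\in G_2$. Then $|z|\leq cm$, so $(xz,h)$ is a segment of length at most $(c+1)m$. By the claim, $e$ is joined to $h$ by at most $10(2c+1)m$ segments of length at most $r$. Move each point of this chain to a nearest point of $H$. This expresses $h$ as a product of at most $10(2c+1)|h|$ elements of the relatively compact set
$$\{h'\in H:|h'|\leq r+2R_1+2\}.$$
The case $n=2$ follows.

\medskip
Finally, let $n>2$ and let $H'$ be the closure of the projection of $H$ to $G'=G_2\times\dots\times G_n$. It has finite covolume in $G'$ and is thus unimodular. By induction, it is compactly generated and quasi-isometrically embedded in $G'$. The group $H$ has finite covolume in $G_1\times H'$ by~\cite[Lemma~1.6]{Ra72}, and is cocompact over both factors. We conclude by applying the case of two factors to $H<G_1\times H'$.
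\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item~\ref{it:fg} is Proposition~\ref{prop:undist} for $H=\Gamma$.

\medskip
The decay of volume in~\ref{it:int} is contained in Lemma~\ref{lem:tail}. As $G\to\Omega$ is a local homeomorphism, each map $B^t\to\Omega_t$ has a Borel section. Using it on $\Omega_t\setminus\Omega_{t-1}$, we get a section $s$ with $|s(\omega)|=\delta(\omega)$. Then
$$|s(\omega)\,g\,s(\omega g)^{-1}|\leq2\delta(\omega)+2|g|.$$
By~\ref{it:fg}, the same bound holds for $|\cdot|_\Gamma$ up to a multiplicative constant. Since $\delta$ has an exponential moment, \ref{it:int} follows.

\medskip
For~\ref{it:gap}, suppose that $f_l\in L^2_0(\Omega)$ are unit vectors with $D(f_l)\to0$. Every weak cluster point is invariant and of mean zero, so $f_l\to0$ weakly. By Lemma~\ref{lem:kernel}, the operator $\one_{\Omega_{R_0}}P$ is Hilbert--Schmidt for every $R_0$. Therefore
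$$\|\one_{\Omega_{R_0}}f_l\|\leq\|\one_{\Omega_{R_0}}Pf_l\|+D(f_l)\longrightarrow0,$$
which contradicts Proposition~\ref{prop:gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
A locally compact group with a finitely generated dense subgroup is compactly generated. Conversely, $\Gamma$ is an irreducible lattice in the product of the closures of its projections, by~\cite[Lemma~1.6]{Ra72}. Thus~\ref{it:crit} follows from Theorem~\ref{thm:main}\ref{it:fg}.

Shalom proved~\ref{it:char} for irreducible lattices that are finitely generated and square-integrable; see Theorem~0.8 and \S1.II in~\cite{Sh}. Both conditions hold by Theorem~\ref{thm:main}.

For~\ref{it:nst}, let $N\lhd\Gamma$ be non-trivial and let $N_i\lhd G_i$ be the closure of its projection. If $N_1$ were trivial, then $N$ would be a non-trivial discrete normal subgroup of $G_2$, which is impossible. Hence $N_1=G_1$, and likewise $N_2=G_2$. We now use two results.
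\begin{itemize}[leftmargin=2em]
\item If both groups $G_i/N_i$ are amenable, then so is $\Gamma/N$~\cite[Theorem~1.3]{BS}.
\item Suppose that $\Gamma$ is finitely generated and square-integrable. If both groups $G_i/N_i$ have property~(T) and no non-zero continuous homomorphism $G\to\RR$ vanishes on $N$, then $\Gamma/N$ has property~(T)~\cite[Theorem~0.1 and \S1.II]{Sh}.
\end{itemize}
The second result applies by Theorem~\ref{thm:main}, since a topologically simple group has no non-zero continuous homomorphism to $\RR$. Being amenable and Kazhdan, $\Gamma/N$ is finite.
\end{proof}

Cocompactness is needed over every factor in Theorem~\ref{thm:main}, as the following known examples show.

\begin{example}
A non-uniform lattice in the automorphism group of a regular locally finite tree is never finitely generated~\cite{BaL}, and need not be weakly cocompact~\cite{BL}. The lattice $\SL_2(\ZZ)<\SL_2(\RR)$ is distorted. These defects persist in the direct product with a uniform lattice, which is cocompact over one of the two factors. Nor is it enough to assume that $\Gamma$ does not virtually split: the lattice on $\RR\times T$ constructed in~\cite[Example~7]{CMerr} has that property and is not finitely generated. It acts cocompactly on $\RR$, but not on the tree $T$.
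\end{example}

\section{Higher finiteness properties}\label{sec:higher}

For a metric space $Z$, let $\Rips_r(Z)$ be the complex whose simplices are the finite subsets of diameter at most $r$. The space $Z$ is \textbf{coarsely $(k-1)$-connected} if for every $r_0$ there is $r\geq r_0$ such that every map $S^{m-1}\to\Rips_{r_0}(Z)$ with $1\leq m\leq k$ is null-homotopic in $\Rips_r(Z)$. By Brown's criterion~\cite{Br}, a discrete group with a proper left invariant metric is of type $\mathrm F_k$ as soon as it is coarsely $(k-1)$-connected.

We keep the notation above, with $H=\Gamma$ as in Theorem~\ref{thm:higher}. Every set of at least $n-k$ indices is then large. Our task is to push discs from $G$ into a bounded neighbourhood of $\Gamma$, and the required estimate is the following.

\begin{lem}\label{lem:depth}
There are $A\geq2$, $C$ and $\beta>0$ such that, for every large $J$, the $J$-walk satisfies
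$$\PP\big(\delta(\omega X_t)>s\big)\leq Ce^{-\beta s}\qquad\text{whenever }A\,\delta(\omega)\leq\max(s,t).$$
\end{lem}

\begin{proof}
Consider a trajectory with $\delta(\omega X_t)>s$. Suppose first that it visits $\Omega_{R_1}$ at some time in $[1,t]$, and let $t-u$ be the last such time. Then $u>s-R_1$. By the Markov property and~\eqref{eq:tail}, such trajectories have total probability at most $\sum_{u>s-R_1}C^{R_1+1}\rho^u$.

The remaining trajectories have probability at most $C^{\delta(\omega)+1}\rho^t$, and they exist only if $t>s-\delta(\omega)$. In that case the hypothesis gives $t\geq s/2$ and $\delta(\omega)\leq2t/A$. If $A$ is so large that $C^{2/A}\leq\rho^{-1/2}$, this probability is at most $C\rho^{t/2}\leq C\rho^{s/4}$.
\end{proof}

Two points of $\ZZ^m$ are \emph{adjacent} if their $\ell^\infty$-distance is at most $1$. A \textbf{grid of mesh $r$} is a map $f\colon Q\to G$, defined on a box $Q=\{0,\dots,N\}^m$, which sends adjacent points to points at distance at most $r$ and sends the boundary $\partial Q$ into $\Gamma$. Its \emph{depth} is the maximum of $\delta\circ f$.

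We triangulate $[0,N]^m$ in the standard way: the simplices are the sets of vertices of a unit cube that are totally ordered for the product order. A grid of mesh $r$ then defines a simplicial map $\partial[0,N]^m\to\Rips_r(\Gamma)$, its \emph{boundary sphere}.

\begin{prop}\label{prop:push}
Let $1\leq m\leq k<n$ and $r\geq1$. There is $D_0$ such that every grid of mesh $r$ and depth $D\geq D_0$ can be replaced by a grid of mesh $r$ and depth at most $D/2$, without changing the homotopy class of the boundary sphere in $\Rips_r(\Gamma)$.
\end{prop}

\begin{proof}
Let $f\colon Q\to G$ be the given grid. Extend it to $\ZZ^m$ by composing with the coordinatewise projection onto $Q$, and denote its components by $f_i$. We require $D_0\geq2A^nr$, and we set $\ell=\lceil2nA^nD\rceil$ and $T=2n\ell$.

We use $n$ shifted tilings of $\ZZ^m$ by cubes, as in the covering theorem of Kolmogorov and Ostrand~\cite{Os}. For $1\leq i\leq n$, define $p_i\colon\ZZ^m\to\ZZ^m$ coordinatewise by
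$$p_i(x)_c=\left\lfloor\frac{x_c+2(i-1)\ell}{T}\right\rfloor.$$
If $x$ and $y$ are adjacent, then so are $p_i(x)$ and $p_j(y)$, for all $i,j$. Let $t_i(x)+1$ be the $\ell^\infty$-distance from $x$ to the complement of its $p_i$-fibre. The inequality $t_i(x)<\ell$ means that, for some $c$, the integer $x_c+2(i-1)\ell$ is congruent modulo $T$ to one of $-\ell,\dots,\ell-1$. For each $c$, this happens for exactly one $i$. Therefore
\begin{equation}\label{eq:ostrand}
t_i(x)\geq\ell\quad\text{for at least $n-m$ indices }i.
\end{equation}

\medskip
The new grid is defined on $Q'=p_1^{-1}(Q)$. Let $\theta(x)$ be the $\ell^\infty$-distance from $x$ to $\partial Q'$. For each $i$ and each $q\in\ZZ^m$, take an independent copy $X^{i,q}$ of the $\{i\}$-walk. We put $f'=f\circ p_1$ on $\partial Q'$. At an interior point $x$, we put
$$f'_i(x)=f_i\big(p_i(x)\big)\,X^{i,\,p_i(x)}_{s_i(x)},\qquad\text{where}\quad s_i(x)=\min\{t_i(x),\ \ell,\ \theta(x)-1\}.$$

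We check that $f'$ has mesh $r$, one component at a time. Let $x,y$ be adjacent. If both are interior and $p_i(x)=p_i(y)$, then $f'_i(x)$ and $f'_i(y)$ differ by at most one step of a walk. In all other cases, any walk appearing in $f'_i(x)$ or $f'_i(y)$ is evaluated at time zero, so these are the values of $f_i$ at two adjacent points.

The map $p_1\colon Q'\to Q$ is simplicial and sends each face of the first box to the corresponding face of the second. On the boundary, it is thus homotopic to a rescaling. Hence the boundary spheres of $f$ and $f'$ are homotopic.

\medskip
We next estimate the depth of $f'(x)$ for an interior point $x$. The element $h=(f_i(p_i(x)))_i$ lies within distance $r$ of $f(p_1(x))$. Put $s=\min\{\ell,\theta(x)-1\}$. The law of $h^{-1}f'(x)$ is
$$\mu_{J_1}*\dots*\mu_{J_s},\qquad\text{where}\quad J_u=\{i:s_i(x)\geq u\}.$$
By~\eqref{eq:ostrand}, the sets $J_u$ are non-empty and large. They are nested, so at most $n$ of them are distinct. Moreover, the measures $\mu_J$ commute. Consequently, $f'(x)$ has the law of the point obtained from $h$ by running $n$ independent walks in succession, each associated with a large set. Their durations, which may be zero, add up to $s$, and we can run the longest one last.

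Suppose that $\theta(x)\leq\ell$. Then $p_1(x)\in\partial Q$, and hence $\delta(h)\leq r\leq A^{-n}D/2$. We apply Lemma~\ref{lem:depth} to the $n$ walks in turn, with the thresholds $A^{a-n}D/2$ for $a=1,\dots,n$.

Suppose that $\theta(x)>\ell$. Then $\delta(h)\leq2D$ and $s=\ell$. We apply Lemma~\ref{lem:depth} to the first $n-1$ walks with the thresholds $2A^aD$ for $a=1,\dots,n-1$. The last walk has duration at least $\ell/n\geq2A^nD$, so we can apply the lemma to it with the threshold $D/2$.

In both cases we obtain
$$\PP\big(\delta(f'(x))>D/2\big)\leq\varepsilon:=nC\exp(-\beta A^{-n}D/2).$$

\medskip
This event depends only on the walks $X^{i,\,p_i(x)}$. It is therefore independent of the family of all the corresponding events at points at distance at least $T$ from $x$. We now use the Lov\'asz local lemma~\cite[Corollary~5.1.2]{AS}: finitely many events of probability at most $\varepsilon$, each independent of the family of all but at most $d$ of the others, can be avoided simultaneously if $e\varepsilon(d+1)\leq1$. Here $d+1\leq(2T)^m$, which is polynomial in $D$ and does not depend on $Q$. For $D_0$ large enough, some choice of the walks thus gives a grid $f'$ of depth at most $D/2$.
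\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
If $k=n$, then $\Gamma$ is cocompact and hence quasi-isometric to $G$. Let $k<n$. We show that $\Gamma$ is coarsely $(k-1)$-connected for the metric induced from $G$.

Given $r_0$, let $r\geq1$ be provided by the coarse connectivity of $G$. For $1\leq m\leq k$, any map $\varphi\colon\partial[0,1]^m\to\Rips_{r_0}(\Gamma)$ extends to a map $F\colon[0,1]^m\to\Rips_r(G)$. Subdivide $[0,1]^m$ into equal cubes. If they are small enough, then for each vertex $x$ the union of the cubes containing $x$ is mapped by $F$ into the open star of some vertex $f(x)$. The map $f$ is a simplicial approximation of $F$. It is a grid of mesh $r$ whose boundary sphere is homotopic to $\varphi$.

By repeated use of Proposition~\ref{prop:push}, we may assume that $f$ has depth less than $D_0$, a constant depending only on $r$ and $m$. Replacing each value of $f$ by a nearest point of $\Gamma$ shows that $\varphi$ is null-homotopic in $\Rips_{r+2D_0}(\Gamma)$.
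\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat}]
Each group $G_i=\Isom(X_i)$ acts properly and cocompactly on $X_i$. Hence $G=\prod_iG_i$ is compactly generated and its orbit maps are quasi-isometries onto $X$. Since balls in $X$ are contractible, $G$ is coarsely $(k-1)$-connected. The lattice $\Gamma$ is cocompact over $G_I$ if and only if it acts cocompactly on $\prod_{i\in I}X_i$. Theorems~\ref{thm:main} and~\ref{thm:higher} therefore apply.
\end{proof}

\section{Further consequences}

We close by indicating how the results above bear on some other statements in the literature.

\begin{list}{\textbullet}{\leftmargin=1em \itemindent=0em}
\setlength{\itemsep}{5pt}
\item Monod's superrigidity theorem for actions on CAT(0) spaces is proved for those non-uniform irreducible lattices that are square-integrable and weakly cocompact~\cite[Theorem~7 and Appendix~B]{Mo}. By Theorem~\ref{thm:main}, both conditions hold whenever the factors are compactly generated.

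\item The finite generation assumed in~\cite{CM} and in~\cite[Theorem~2]{CMerr} is automatic for the lattices of Corollary~\ref{cor:cat}. For any other lattice in a product, Corollary~\ref{cor:rigid}\ref{it:crit} reduces it to a property of the closures of the projections.

\item The conclusion of Corollary~\ref{cor:rigid}\ref{it:nst} passes to the finite index subgroups of $\Gamma$, since their projections remain dense. Thus every irreducible lattice in a product of two non-discrete, compactly generated, topologically simple groups is finitely generated and hereditarily just infinite.

\item A lattice in a product of at least three compactly presented groups is finitely presented as soon as it projects densely to every product of two factors. This is the case $k=2$ of Theorem~\ref{thm:higher}.

\item The type $\mathrm F_k$ in Theorem~\ref{thm:higher} cannot be improved to $\mathrm F_{k+1}$. Let $\mathcal O_S$ be the ring of $S$-integers of a global function field, with $|S|=k+1$. The lattice $\SL_2(\mathcal O_S)$ acts on a product of $k+1$ trees, cocompactly on any $k$ of them. Stuhler~\cite{St} proved that it is of type $\mathrm F_k$ but not $\mathrm F_{k+1}$. For arithmetic groups with factors of higher rank, the theorem of Bux--K\"ohl--Witzel~\cite{BKW} gives more than Theorem~\ref{thm:higher}, which only counts factors.
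\end{list}

\end{document}
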